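# Empirical entropy and minimax risk in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study regression with square loss over convex classes whose empirical $\varepsilon$-entropy grows as $\varepsilon^{-p}$. For $p>2$ the rate $n^{-2/(2+p)}$ is attainable in well-specified models, while least squares is only guaranteed the rate $n^{-1/p}$. We show that the slower rate is optimal in polynomial time. For every $p>2$ and $\delta>0$ we construct explicit convex classes with this entropy on which least squares is computable in polynomial time. If learning parity with noise is hard, every polynomial-time estimator, proper or not, has risk at least $n^{-1/p-\delta}$ on these classes. Thus, in polynomial time, risk and regret have the same worst-case exponent for $p>2$, as they do for $p<2$. Under the learning with errors assumption we prove an analogous result in the Gaussian sequence model: least squares has risk $O(\sqrt{nW})$ on a convex set with minimax risk $W$, and no polynomial-time estimator improves this guarantee by a power of $n$. Finally, we obtain a polynomial gap assuming only that NP has no randomized quasi-polynomial time algorithms.

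## 1. Introduction

Suppose that we observe $n$ independent copies of a pair $(X,Y)$ with $X\in\mathcal X$ and $Y\in[0,1]$. Let $\mu$ be the law of $X$, let $\eta(x)=\mathbb E[Y\mid X=x]$, and let $\|\cdot\|$ be the norm of $L_2(\mu)$. The *regret* of an estimator $\hat f$ with respect to a class $\mathcal F$ of $[0,1]$-valued functions is

$$\mathbb E\|\hat f-\eta\|^2-\inf_{f\in\mathcal F}\|f-\eta\|^2 .$$

The model is *well-specified* if $\eta\in\mathcal F$. For a known $\mu$, the worst-case risk of $\hat f$ and the minimax risk are

$$\mathcal R_n(\hat f,\mathcal F)=\sup_{\eta\in\mathcal F}\mathbb E\|\hat f-\eta\|^2,\qquad W_n(\mathcal F)=\inf_{\hat f}\mathcal R_n(\hat f,\mathcal F).$$

The supremum extends over all conditional laws of $Y$ with regression function in $\mathcal F$.

Rakhlin, Sridharan and Tsybakov [25] compared risk and regret for classes with empirical entropy $\varepsilon^{-p}$. For $p<2$ both have the rate $n^{-2/(2+p)}$, and for convex classes least squares attains it. For $p>2$ their bound on the regret is $n^{-1/p}$, which is also the classical bound for least squares [6], whereas the risk retains the rate $n^{-2/(2+p)}$.

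The procedures that attain the faster rate in general enumerate a net of exponential size. Least squares over a convex class, on the other hand, is a convex program. This leaves the following question, raised in various forms in [19, 22]:

*If least squares over a convex class can be computed in polynomial time, can the minimax rate be attained in polynomial time as well?*

We show that it cannot, and we determine the best possible exponent: it is the exponent of least squares. The lower bounds apply to all polynomial-time algorithms. The estimator has the full description of the class, knows the design distribution, and may take values outside the class. Such bounds necessarily rest on a hardness assumption. We use two standard assumptions of cryptography, and we give a weaker bound under a worst-case assumption on NP.

Section 2 fixes the notation and the assumptions, and Section 3 states the results. Section 4 compares the rates and explains the construction. Section 5 discusses earlier work. The theorems are proved in Sections 6–8, and the Appendix contains the proofs of the auxiliary facts.

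## 2. Notation

We write $|u|$ for the Euclidean norm of a vector and $\mathcal N(\mathcal F,\rho,\nu)$ for the $\rho$-covering number of $\mathcal F$ in $L_2(\nu)$. The empirical measure of $X_1,\dots,X_n$ is $\mu_n$. Constants $C,c>0$ may depend on $p$ and $\delta$, and $n$ is assumed large enough in terms of these parameters. Our entropy condition is

$$\mathbb E\log\mathcal N(\mathcal F,\rho,\mu_n)\le\rho^{-p}\quad(\rho>0),\qquad \log\mathcal N(\mathcal F,\rho,\mu)\le\rho^{-p}\quad(\rho\ge n^{-1/p}).\tag{1}$$

A family of convex classes, each given by a finite description, is *tractable* if a polynomial-time algorithm solves the following problem. Given the description, any points $x_i$ and any rational numbers $u_i$, return a function in the class that maximizes $\sum_iu_if(x_i)$. The function is returned as a circuit. Tractable families of convex subsets of $\mathbb R^n$ are defined in the same way.

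For a tractable family, the ellipsoid method [13] computes the least squares estimator on every sample, with arbitrary labels, to accuracy $2^{-b}$ in time polynomial in $b$ and the input length.

A *polynomial-time estimator* is a randomized algorithm that receives the description and the sample and evaluates $\hat f$ at any given point in polynomial time. In Theorems 1–3 it may be a family of circuits of polynomial size.

A probability is *negligible* if it decreases faster than every power of the dimension. The two average-case assumptions are as follows.

**Assumption LPN** (learning parity with noise [8]). Let $s$ be uniform on $\mathbb F_2^K$. A sample is a pair $(a,\langle a,s\rangle+e)$, where $a$ is uniform on $\mathbb F_2^K$ and $e$ is an independent Bernoulli$(1/4)$ bit. Circuits of size polynomial in $K$ recover $s$ from independent samples with negligible probability.

**Assumption LWE** (learning with errors [26]). Let $\chi$ be the law of the integer nearest to an $N(0,k)$ variable, conditioned to lie in $[-k,k]$. Let $s\sim\chi^k$, and let $Q\ge k$ be a prime power bounded by a polynomial in $k$. A sample is a pair $(a,\langle a,s\rangle+e \bmod Q)$, where $a$ is uniform on $\mathbb Z_Q^k$ and $e\sim\chi$. Circuits of size polynomial in $k$ recover $s$ from independent samples with negligible probability.

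By [26, 1], Assumption LWE follows from the worst-case quantum hardness of approximating shortest lattice vectors within polynomial factors.

## 3. Main results

We begin with the benchmarks. For $p>2$, condition (1) implies

$$W_n(\mathcal F)\le Cn^{-2/(2+p)},\qquad \mathbb E\|\hat f^{\rm ls}-\eta\|^2-\inf_{f\in\mathcal F}\|f-\eta\|^2\le Cn^{-1/p},\tag{2}$$

where $\hat f^{\rm ls}$ is the least squares estimator. The second bound holds for every $\eta$. Both bounds are standard, and their short proofs are recalled in the Appendix.

**Theorem 1.** *Let $p>2$ and $\delta>0$. There is an explicit tractable sequence of convex classes $\mathcal F_n$ on finite sets, described by $n$ in unary, that satisfy (1) for the uniform distribution $\mu$. Under Assumption LPN, every polynomial-time estimator satisfies*

$$\mathcal R_n(\hat f,\mathcal F_n)\ge n^{-1/p-\delta}$$

*for all large $n$.*

**Remarks.**

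1. The classes are deterministic and the estimator may be a circuit family. The bound therefore covers estimators tailored to $\mathcal F_n$ after unlimited preprocessing.
2. The worst-case regret is at least the worst-case risk. By (2) and Theorem 1, both have the exponent $1/p$ in polynomial time. In the worst case over tractable classes, knowing that the model is well-specified does not improve the rate.

In Theorem 1 the population entropy is controlled only down to the scale $n^{-1/p}$, which is all that (2) requires. The next theorem controls it at every scale. Its classes also have a minimax risk that is at most the square of the rate of least squares.

**Theorem 2.** *Let $p>2$ and $\delta>0$. There are a tractable family of convex classes on finite sets, with uniform $\mu$, and a randomized algorithm that in time polynomial in $n$ generates a description of a class $\mathcal F$ with the following properties.*

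*(i) With probability $1-o(1)$, the class belongs to the family, both inequalities in (1) hold for all $\rho>0$, and $W_n(\mathcal F)\le n^{-2/p}$.*

*(ii) Under Assumption LWE, every polynomial-time estimator satisfies $\mathcal R_n(\hat f,\mathcal F)\ge n^{-1/p-\delta}$ with probability $1-o(1)$ over the description.*

We now turn to the Gaussian sequence model $Y=\theta+Z$, where $Z\sim N(0,I_n)$ and $\theta$ lies in a closed convex set $T\subset\mathbb R^n$. Write

$$\mathcal R(\hat\theta,T)=\sup_{\theta\in T}\mathbb E|\hat\theta-\theta|^2,\qquad W(T)=\inf_{\hat\theta}\mathcal R(\hat\theta,T).$$

For every such $T$, least squares satisfies (see the Appendix and [24])

$$\mathcal R(\hat\theta^{\rm ls},T)\le C\sqrt{nW(T)}.\tag{3}$$

**Theorem 3.** *Let $\beta\in(0,1)$ and $\delta>0$. There are a tractable family of centrally symmetric polytopes and a randomized algorithm that in time polynomial in $n$ generates a description of a set $T\subset\mathbb R^n$ with the following properties.*

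*(i) With probability $1-o(1)$, the set belongs to the family and $W(T)\le n^\beta$.*

*(ii) Under Assumption LWE, every polynomial-time estimator satisfies $\mathcal R(\hat\theta,T)\ge n^{(1+\beta)/2-\delta}$ with probability $1-o(1)$ over the description.*

Thus the exponent in (3) is optimal in polynomial time at every level $n^\beta$ of the minimax risk. In particular, no polynomial-time estimator comes within a factor $n^{1/2-\delta}$ of the minimax risk on all tractable convex sets.

The last theorem needs no average-case assumption.

**Theorem 4.** *Let $\delta>0$. There is a tractable family of centrally symmetric polytopes with the following property. Suppose that a polynomial-time estimator satisfies $\mathcal R(\hat\theta,T)\le n^{1/4-\delta}$ for all large $n$ and all members $T\subset\mathbb R^n$ with $W(T)\le2$. Then every problem in NP can be solved on inputs of length $z$ in randomized time $\exp((\log z)^{O(1)})$.*

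## 4. Comparison with least squares and with skeleton aggregation

Table 1 lists the worst-case rates over tractable convex classes. The first row is known; see [25, Theorem 2 and Section 7], where the entropy is bounded over all samples. The last two entries of the second row follow from (2) and Theorem 1, and hold up to factors $n^\delta$.

**Table 1.** Rates under entropy growth $\varepsilon^{-p}$.

| Regime | Risk of skeleton aggregation | Risk in polynomial time | Regret in polynomial time |
|---|---|---|---|
| $p<2$ | $n^{-2/(2+p)}$ | $n^{-2/(2+p)}$ | $n^{-2/(2+p)}$ |
| $p>2$ | $n^{-2/(2+p)}$ | $n^{-1/p}$ | $n^{-1/p}$ |

Each of our classes is the convex hull of two parts. The first is a massive set of small radius $\varepsilon$. The second is a small set of long vectors, of squared norm slightly less than $\varepsilon$. Skeleton aggregation ignores the first part and searches the second.

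A linear functional prefers a long vector to the massive part only if its correlation with that vector exceeds roughly $\sqrt\varepsilon$. The correlation between the data and the true vector is slightly below this level. We therefore need a code with a sharp computational threshold. Above the threshold it must be list-decodable on *every* input, so that the class is tractable. Just below the threshold it must be hard to decode from random noise.

In Theorem 1 the support of a long vector is the graph of a polynomial with coefficient vector $s$, and its signs are parities of the same $s$. A functional that prefers the vector must concentrate on its support, and Reed–Solomon decoding then reveals $s$. A binary label at a new point, however, gives away the support only through the sign. The resulting sample can be generated exactly from noisy parities.

This construction fails under Gaussian noise, and also when design points repeat, because second moments then expose the support. For Theorems 2 and 3 we replace the support by Gaussian codewords. The codewords that correspond to wrong values of the polynomial add up to form part of the noise.

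Our results have two limitations. The classes are constructed for each $n$, and nothing follows for a particular classical class. Also, (1) concerns samples drawn from $\mu$, whereas the rates in [25] are stated for the supremum of the entropy over all samples. We do not know whether Theorem 1 holds under that stronger condition.

## 5. Historical remarks and comparison with previous work

The description of minimax rates by entropy goes back to Le Cam [20], Birgé [5], and Yang and Barron [29]. Neykov [21] extended it to all bounded convex sets in the Gaussian sequence model. Birgé and Massart [6] proved the bound $n^{-1/p}$ for minimum contrast estimators and showed that such estimators can be suboptimal. Later examples include general convex constraints [11, 24] and convex regression [17].

Efficient optimal estimators are known in special cases, such as convex regression in fixed dimension [18]. Kur, Putterman and Rakhlin [19] showed that the suboptimality of least squares is due to its bias, and called for efficient debiasing methods. Theorems 1–4 show that no such method works for all tractable classes.

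The closest earlier work is that of Neykov [22]. He constructs polynomial-time, nearly minimax estimators for certain type-2 bodies. He also argues, from the low-degree conjecture for planted submatrix recovery, that this is impossible for all symmetric bodies with an efficiently computable gauge. Our bounds are proved by reductions from LPN, LWE and NP. The first three match the exponent of least squares for every $p>2$ and every $\beta\in(0,1)$.

In the usual examples of computational gaps, such as sparse principal components and sparse regression [4, 30], optimization over the parameter set is itself hard. Chandrasekaran and Jordan [10] study the cost of replacing it by a convex relaxation. Here optimization is easy, and it is the estimation problem that is hard. Gaps in sample complexity have been obtained from codes and cryptography in [12], and from NP-hardness by encoding witnesses in [7].

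Several of our tools are borrowed.

- Hiding a long segment behind a ball is familiar from oracle lower bounds in convex geometry [9].
- Weighted and concatenated list decoding are developed in [15, 16, 14].
- Randomizing a sample according to a guess about the secret comes from search-to-decision reductions [26], and is related to circular security [1].
- Removing the LWE error by rounding is from [3], and soft covering is due to Wyner [28].
- The iteration in Section 8 is the exponential amplification argument of Paturi and Pudlák [23].

## 6. Proof of Theorem 1

We first state three lemmas, which are proved in the Appendix.

Call a finite family of rational vectors $(\theta_s)$ *$R$-decodable* if two tasks can be done in polynomial time. The first is to compute $\theta_s$ from $s$. The second is, given $u$, to compute a list of indices that contains every $s$ with $|\langle u,\theta_s\rangle|>R|u|$.

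For a prime power $q$, an integer $k\le q$ and $s\in\mathbb F_q^k$, put

$$P_s(b)=\sum_{i=1}^ks_ib^{i-1},\qquad G_s=\{(b,P_s(b)):b\in\mathbb F_q\},\qquad \lambda=\big\lceil\sqrt{k(1+2\log q)}\,\big\rceil .$$

**Lemma 5.** *The indicator vectors $\mathbf 1_{G_s}\in\mathbb R^{q\times q}$ are $\lambda$-decodable, in time polynomial in $q$ and the input length.*

For $R>0$ and $h\in(0,\infty]$, let $M(R,h)\subset\mathbb R^N$ be the convex hull of all signed permutations of the vector with coordinates

$$w_j=\min\{h,\ R/\lfloor\sqrt j\rfloor\},\qquad j=1,\dots,N.$$

**Lemma 6.** *Let $(\theta_s)\subset[-h,h]^N$ be $R$-decodable, and let $M=M(R,h)$.*

*(i) We have $M\subset[-h,h]^N$, and $|v|^2\le4R^2(1+\log N)$ for all $v\in M$.*

*(ii) Given $u$, one can compute in polynomial time a maximizer of $\langle u,\cdot\rangle$ over $M$, and a list that contains every $s$ with $|\langle u,\theta_s\rangle|>\max_{v\in M}\langle u,v\rangle$.*

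*(iii) If $|\theta_s|>3R$ and $|u-\theta_s|\le|\theta_s|/2$, then the decoder applied to $u$ lists $s$.*

By (ii), the set $\operatorname{conv}(M\cup\{\pm\theta_s:s\in\mathcal S\})$ is tractable whenever membership in $\mathcal S$ can be tested in polynomial time.

**Lemma 7.** *In a Hilbert space of dimension $d\le\infty$, let the elements of $\mathcal M$ have norm at most $\varepsilon$, and let those of a finite set $\Theta$ have norm at most $r$. For $p\ge1$, the logarithm of the $\rho$-covering number of $\operatorname{conv}(\mathcal M\cup\Theta)$ is at most*

$$2d\,(2\varepsilon/\rho)^p+8r^2\rho^{-2}\log(\#\Theta+1).$$

*The first term can be omitted if $\rho\ge2\varepsilon$.*

Decreasing $\delta$ strengthens the theorems, so we assume $1/p+\delta/2<1/2$. In this section and the next,

$$k=\lceil n^{\delta/2}\rceil,\qquad n^{1/p+\delta/2}\le q\le2n^{1/p+\delta/2},\qquad \varepsilon=n^{-1/p-\delta/5}.\tag{4}$$

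**Proof of Theorem 1.** *The class.* Let $q$ in (4) be a power of two and put $K=k\log_2q$. Identify $\mathbb F_q$ with $\mathbb F_2^{\log_2q}$ and $\mathbb F_q^k$ with $\mathbb F_2^K$. Let $\mathcal X=\mathbb F_q^2\times\mathbb F_2^K$, and call the set of points $(b,x,a)$ with given $(b,x)$ a *cell*. Define

$$g_s(b,x,a)=\tfrac14\,\mathbf 1\{x=P_s(b)\}\,(-1)^{\langle a,s\rangle},\qquad s\in\mathbb F_2^K .$$

Let $M=M(\lambda,1/4)\subset\mathbb R^{q\times q}$. Let $\mathcal M$ be the set of functions $f$ for which some $v\in M$ satisfies $|f(b,x,a)|\le v(b,x)$ for all $(b,x,a)$. This set is convex. Put

$$\mathcal F_n=\tfrac12+\operatorname{conv}\big(\mathcal M\cup\{g_s:s\in\mathbb F_2^K\}\big).$$

All functions in $\mathcal F_n$ take values in $[1/4,3/4]$.

*Tractability.* After merging repeated points, we are given a function $u$ on $\mathcal X$ whose support is listed. Set $U(b,x)=\sum_a|u(b,x,a)|$. Then

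$$\max_{f\in\mathcal M}\langle u,f\rangle=\max_{v\in M}\langle U,v\rangle,\qquad \langle u,g_s\rangle\le\langle U,\tfrac14\mathbf 1_{G_s}\rangle .$$

The first maximum is attained at $f=v\operatorname{sign}(u)$, where $v\ge0$ attains the second. By Lemmas 5 and 6(ii), we can list every $s$ for which $\langle u,g_s\rangle$ exceeds this maximum. Comparing the candidates gives a maximizer over $\mathcal F_n$.

*Entropy.* Let $\nu$ be a probability measure that gives each cell mass at most $2/q^2$. By Lemma 6(i) and (4), every $f\in\mathcal M$ satisfies

$$\int f^2\,d\nu\le 8\lambda^2(1+2\log q)/q^2\le\varepsilon^2 .$$

Also $\int g_s^2\,d\nu\le1/q$. We apply Lemma 7 for $\rho\le1$; for $\rho>1$ the entropy is zero. Its second term is at most $8(K+1)q^{-1}\rho^{-p}=o(1)\rho^{-p}$.

For $\nu=\mu$ and $\rho\ge n^{-1/p}>2\varepsilon$, the first term is absent. This proves the second inequality in (1).

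For $\nu=\mu_n$ we have $d\le n$ and $n\varepsilon^p\to0$, so the first term is also $o(1)\rho^{-p}$. By the Chernoff bound, $\mu_n$ violates the condition on the cells with probability at most $q^2e^{-n/(3q^2)}=o(1/n)$. On that event we use the volume bound $n\log(1+1/\rho)\le n\rho^{-p}$. This proves the first inequality in (1).

*Generating the sample.* Let $(a',y')$ be an LPN sample, so that $y'=\langle a',s\rangle+e$. Draw $b,x,\tau$ independently and uniformly from $\mathbb F_q$. Let $B_b$ be the binary matrix of the $\mathbb F_2$-linear map $s\mapsto P_s(b)$, and set

$$a=a'+B_b^{\top}\tau,\qquad y=y'+\langle\tau,x\rangle .$$

Then $a$ is uniform and independent of $(b,x,\tau,e)$, and

$$y=\langle a,s\rangle+e+\langle\tau,\,x+P_s(b)\rangle .$$

If $x=P_s(b)$, the last term vanishes. Otherwise it is a fair bit, independent of $a$ and $e$. Hence $X=(b,x,a)$ is uniform on $\mathcal X$, and $Y=\mathbf 1\{y=0\}$ has regression function exactly $\eta_s=\frac12+g_s\in\mathcal F_n$.

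*Recovering the secret.* Suppose that $\mathcal R_n(\hat f,\mathcal F_n)<n^{-1/p-\delta}$ for infinitely many $n$. Run $\hat f$ on $n$ observations generated as above. For each cell draw a uniform $a_{b,x}$ and put $u(b,x)=|\hat f(b,x,a_{b,x})-\frac12|$. Since $|g_s|=\frac14\mathbf 1_{G_s}$,

$$\mathbb E\big|u-\tfrac14\mathbf 1_{G_s}\big|^2\le q^2\,\mathbb E\|\hat f-\eta_s\|^2\le2qn^{-\delta/2}=o(q).$$

On the other hand, $|\frac14\mathbf 1_{G_s}|=\sqrt q/4>3\lambda$. By Markov's inequality and Lemma 6(iii), the decoder lists $s$ with probability $1-o(1)$. The list has size polynomial in $n$, and $n\le K^{2/\delta}$. A random element of the list therefore equals $s$ with non-negligible probability, contrary to Assumption LPN. $\square$

## 7. Proofs of Theorems 2 and 3

In this section real numbers are rounded to $n$ binary digits. This changes norms and total variation distances by $2^{-n}n^{O(1)}$, and we ignore these changes. For Theorem 3 we take $p=2/(1-\beta)$.

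Let $q$ in (4) be a prime, so that $q>2k$, and put

$$J=\lfloor n/q^2\rfloor,\qquad N=q^2J\in[n/2,n],\qquad t=\lceil4p\rceil,\qquad Q=q^{t+1}.$$

Note that $q^t\ge n^4$. For $z\in\mathbb Z_Q=\{0,\dots,Q-1\}$, let $[z]=\lfloor qz/Q\rfloor\in\mathbb F_q$ be its leading digit in base $q$. This map is applied to vectors coordinatewise.

The *description* consists of the following independent objects:

- vectors $c(x,y)\sim N(0,I_q/(2q))$, for $x\in\mathbb F_q$ and $y\in\mathbb F_q^t$;
- uniform matrices $A_{b,j,x}\in\mathbb Z_Q^{t\times k}$, for $b,x\in\mathbb F_q$ and $1\le j\le J$;
- a pair $(A_0,z_0)$, where $A_0\in\mathbb Z_Q^{k\times k}$ is uniform, $z_0=A_0s^*+e_0$, and $s^*,e_0\sim\chi^k$.

Its length is polynomial in $n$. The vector $s^*$ is not part of it.

Split $\mathbb R^N$ into $qJ$ blocks of length $q$, indexed by $(b,j)$. For $s\in\{-k,\dots,k\}^k$, define $\theta_s\in\mathbb R^N$ by

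$$(\theta_s)_{b,j}=c\big(x,[A_{b,j,x}\,s]\big),\qquad\text{where }x=P_s(b).$$

Here $P_s$ is computed modulo $q$. Call $s$ *admissible* if every coordinate of $z_0-A_0s$ is congruent modulo $Q$ to an integer in $[-k,k]$.

Finally, let $m=\lceil\log n\rceil$ and $\psi(z)=\Phi(z/\sqrt m)-\frac12$, where $\Phi$ is the standard normal distribution function. The function $\psi$ is odd and increasing, and it satisfies $|\psi(z)|\le\min(|z|,\frac12)$. Moreover, $\psi(z)\ge z/(3\sqrt m)$ on $[0,\frac12]$. We apply it to vectors coordinatewise.

**Lemma 8.** *With probability $1-o(1)$ over the description:*

*(i) $s^*$ is the only admissible index;*

*(ii) both $(\theta_s)$ and $(\psi(\theta_s))$ are $R$-decodable, with $R=\lceil\lambda\sqrt{8tJ\log q}\,\rceil$;*

*(iii) for all $s$, we have $|\theta_s|^2\ge qJ/16$ and $qJ/(144m)\le|\psi(\theta_s)|^2\le8tqJ\log q$.*

**Proof.** (i) If $s\ne s^*$, some coordinate of $s-s^*$ is a unit modulo $Q$, because $q>2k$. Hence $A_0(s-s^*)$ is uniform. By the union bound, a second admissible index exists with probability at most $((2k+1)^2/Q)^k=o(1)$.

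(ii) Let $\phi$ be either the identity or $\psi$. For a map $y(\cdot):\mathbb F_q\to\mathbb F_q^t$, let $\Gamma$ be the $q\times q$ matrix with rows $\phi(c(x,y(x)))$. Its entries are independent, symmetric, and dominated in absolute value by $N(0,1/(2q))$ variables. So for unit vectors $u,v$,

$$\mathbb P(v^\top\Gamma u>\tau)\le e^{-q\tau^2}.$$

The operator norm of $\Gamma$ is at most twice the maximum of $v^\top\Gamma u$ over a $1/4$-net of the sphere, and such a net has at most $9^q$ points. Take $\tau^2=2t\log q$ and a union bound over the $q^{tq}$ maps $y(\cdot)$. Outside an event of probability $(81q^{-t})^q$,

$$\sum_x\max_y\langle u,\phi(c(x,y))\rangle^2\le8t\log q\;|u|^2\qquad\text{for all }u\in\mathbb R^q.\tag{5}$$

Given $u\in\mathbb R^N$, compute by enumeration

$$U(b,x)=\sum_{j=1}^J\max_y|\langle u_{b,j},\phi(c(x,y))\rangle| .$$

Then $|\langle u,\phi(\theta_s)\rangle|\le\langle U,\mathbf 1_{G_s}\rangle$. By the Cauchy–Schwarz inequality and (5), $|U|^2\le8tJ\log q\,|u|^2$. Now apply Lemma 5 to $U$. Each polynomial in the list corresponds to at most one $s\in\{-k,\dots,k\}^k$.

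(iii) The upper bound follows from (5) with $u=\psi(c(x,y))$. For the lower bounds, each coordinate of $c(x,y)$ exceeds $(8q)^{-1/2}$ in absolute value with probability greater than $0.6$. By Hoeffding's inequality, outside an event of probability $q^{t+1}e^{-q/50}$, every $c(x,y)$ has at least $q/2$ such coordinates. Both lower bounds follow. $\square$

The next lemma is the main step. The simulator does not know the values $P_{s^*}(b)$, so it adds up one codeword for every possible value.

**Lemma 9.** *From $k+tN$ LWE samples with secret $s^*$, one can compute in polynomial time a description $\mathsf d$ and a vector $\tilde Y\in\mathbb R^N$. The law of $(s^*,\mathsf d,\tilde Y)$ is within $o(1)$ in total variation of the law of $(s^*,\mathsf d,\theta_{s^*}+Z)$, where $\mathsf d$ has the distribution specified above and $Z\sim N(0,I_N)$ is independent.*

**Proof.** Use $k$ samples for $(A_0,z_0)$ and draw the vectors $c(x,y)$. For each triple $(b,j,x)$, stack $t$ fresh samples as $(A',z')$, where $z'=A's^*+e$, and draw a uniform $\tau\in\mathbb F_q^t$. With $v_b=(1,b,\dots,b^{k-1})^\top$, set

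$$A_{b,j,x}=A'+\frac Qq\,\tau v_b^\top,\qquad \tilde y_{b,j,x}=\Big[z'+\frac Qq\,\tau x\Big].$$

The matrix $A_{b,j,x}$ is uniform and independent of $(\tau,e,s^*)$, so the description has the required law. Adding $(Q/q)r$ to a residue adds $r$ to its leading digit modulo $q$. Therefore

$$\tilde y_{b,j,x}=[A_{b,j,x}s^*+e]+\tau\,(x-P_{s^*}(b)).\tag{6}$$

Output

$$\tilde Y_{b,j}=\sum_{x\in\mathbb F_q}c(x,\tilde y_{b,j,x})+\sigma Z_{b,j},\qquad\sigma^2=\frac{q+1}{2q},$$

where the $Z_{b,j}$ are independent standard Gaussian vectors.

Consider first the term with $x=P_{s^*}(b)$. If $s^*\ne0$, then $A_{b,j,x}s^*$ is uniform. Adding $e$ then changes one of its $t$ leading digits with probability at most $tkq/Q$. Outside an event of probability at most $2^{-k}+qJtkq^{-t}=o(1)$, this term equals $(\theta_{s^*})_{b,j}$ in every block. We may therefore replace it by $(\theta_{s^*})_{b,j}$.

By (6), the remaining indices $\tilde y_{b,j,x}$ are independent and uniform, conditionally on $(s^*,\mathsf d)$. Let $\varphi_c$ be the density of $N(c,\sigma^2I_q)$, and let $\bar\varphi$ be that of $N(0,(\sigma^2+\frac1{2q})I_q)$. The conditional density of $c(x,\tilde y_{b,j,x})+\sigma Z_{b,j}$ is

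$$\pi_x=q^{-t}\sum_y\varphi_{c(x,y)} .$$

The summands are independent with mean $\bar\varphi$. A Gaussian integral gives $\mathbb E\int\varphi_{c(x,y)}^2/\bar\varphi=(1+\frac1{2q\sigma^2})^q\le e$. Hence

$$\mathbb E\int\frac{(\pi_x-\bar\varphi)^2}{\bar\varphi}\le(e-1)\,q^{-t},\qquad \mathbb E\,\mathrm{TV}(\pi_x,\bar\varphi)\le q^{-t/2}\le n^{-2}.$$

Now replace the remaining codewords, one at a time, by fresh $N(0,I_q/(2q))$ vectors. Each replacement changes the conditional law of $\tilde Y$ by at most $\mathrm{TV}(\pi_x,\bar\varphi)$, since the other summands are conditionally independent of the replaced codeword and of $Z_{b,j}$. There are fewer than $N$ replacements, so the expected total change is at most $1/n$. After the last one, the noise is Gaussian with variance $\frac{q-1}{2q}+\sigma^2=1$ in each coordinate. $\square$

We record two consequences of (4):

$$4R^2(1+\log n)\le CJk\log^3n\le N\varepsilon^2,\qquad \frac{qJ}{mR^2}\to\infty.\tag{7}$$

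In both theorems, the tractable family consists of the descriptions that satisfy the conclusions of Lemma 8.

**Proof of Theorem 3.** Append $n-N$ zeros to the vectors $\theta_s$, and append independent standard Gaussian coordinates to $\tilde Y$. Put

$$T=\operatorname{conv}\big(M(R,\infty)\cup\{\pm\theta_s:s\text{ admissible}\}\big)\subset\mathbb R^n .$$

Tractability follows from Lemmas 6(ii) and 8(ii). By Lemmas 6(i) and 8(i) and by (7), every point of $T$ is within squared distance $n\varepsilon^2$ of the line spanned by $\theta_{s^*}$. Projecting $Y$ on this line gives $W(T)\le1+n\varepsilon^2\le n^{1-2/p}=n^\beta$.

Suppose that (ii) fails. Then there is $\alpha>0$ such that, for infinitely many $n$, the bound $\mathcal R(\hat\theta,T)<n^{1-1/p-\delta}$ holds with probability at least $\alpha$ over the description. By Lemma 8(iii) and (4), this bound is smaller than $|\theta_{s^*}|^2/8$.

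For such a description, the estimator applied to $\theta_{s^*}+Z$ satisfies $|\hat\theta-\theta_{s^*}|\le|\theta_{s^*}|/2$ with probability at least $1/2$. By (7) and Lemma 6(iii), the decoder then lists $s^*$, which we recognize as the admissible index. Running this procedure on the output of Lemma 9 solves LWE with probability at least $\alpha/2-o(1)$. Since $n$ and $Q$ are polynomial in $k$, this contradicts Assumption LWE. $\square$

**Proof of Theorem 2.** Let $\mathcal X=\{1,\dots,N\}$ and

$$\mathcal F=\tfrac12+\operatorname{conv}\big(M(R,\tfrac12)\cup\{\pm\psi(\theta_s):s\text{ admissible}\}\big).$$

This class takes values in $[0,1]$, and it is tractable by Lemmas 6(ii) and 8(ii).

*Proof of (i).* Apply Lemma 7 in $L_2(\mu)$ with $d=N$, $\#\Theta=2$ and $r^2=8t(\log q)/q$. By (7), it gives $\log\mathcal N(\mathcal F,\rho,\mu)\le n^{-c}\rho^{-p}$ for all $\rho>0$.

Let $m^*$ be the largest multiplicity of a point in the sample. Then

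$$\mathbb P(m^*>m)\le N\binom nmN^{-m}\le n(2e/m)^m,\tag{8}$$

which decreases faster than every power of $n$. Since $\int f^2d\mu_n\le m^*\|f\|^2$, we obtain

$$\mathbb E\log\mathcal N(\mathcal F,\rho,\mu_n)\le n^{-c}\,\mathbb E(m^*)^{p/2}\,\rho^{-p}\le\rho^{-p}.$$

The class lies within distance $\varepsilon$ of a segment, so it has an $(\varepsilon+1/n)$-net of $n$ functions. By (9) in the Appendix, $W_n(\mathcal F)\le(\varepsilon+1/n)^2+C(\log n)/n\le n^{-2/p}$.

*Proof of (ii).* We convert a Gaussian observation $Y=\theta_{s^*}+Z$ into a regression sample. For each $i\le N$, draw independent standard Gaussian variables $\zeta_{i,1},\dots,\zeta_{i,m}$ with average $\bar\zeta_i$. The variables

$$Y_i+\sqrt m\,(\zeta_{i,l}-\bar\zeta_i),\qquad l=1,\dots,m,$$

are independent with law $N(\theta_{s^*}(i),m)$. The indicators that they are positive are therefore independent Bernoulli variables with mean $\eta(i)$, where $\eta=\frac12+\psi(\theta_{s^*})\in\mathcal F$.

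Draw $n$ uniform design points, and give the $l$th occurrence of the point $i$ the $l$th of these labels. By (8), enough labels are available with probability $1-o(1)$.

If $\mathcal R_n(\hat f,\mathcal F)<n^{-1/p-\delta}$, then by Lemma 8(iii) the vector $u=\hat f-\frac12\in\mathbb R^N$ computed from a genuine sample satisfies

$$\mathbb E|u-\psi(\theta_{s^*})|^2\le Nn^{-1/p-\delta}\le|\psi(\theta_{s^*})|^2/8 .$$

We conclude as in the proof of Theorem 3, using the decoder for $(\psi(\theta_s))$. $\square$

## 8. Proof of Theorem 4

We may assume $\delta<1/4$. Let $\mathsf C$ be a Boolean circuit with $K$ inputs, where $K$ exceeds a sufficiently large constant $K_0$. Choose a prime $q\in[K^2,2K^2]$, and put $n=q^2$ and $L=\lceil K^{1-\delta}\rceil$. Choose a rational $a>0$ with $L/4\le a^2q\le L$.

Regard $s\in\{0,1\}^K$ as an element of $\mathbb F_q^K$, and set $\theta_s=a\mathbf 1_{G_s}$. By Lemma 5 with $k=K$, these vectors are $R$-decodable with $R=a\lambda$. The sets

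$$T_{\mathsf C}=\operatorname{conv}\big(M(R,\infty)\cup\{\pm\theta_s:\mathsf C(s)=1\}\big),$$

described by $\mathsf C$, form a tractable family. Moreover,

$$4R^2(1+\log n)\le CK^{-\delta}\log^2K\le1 .$$

*Step 1: the estimator finds a witness from pure noise.* Suppose that $\mathsf C$ has exactly one satisfying assignment $s$. Then $T_{\mathsf C}$ lies within distance $1$ of a line, so $W(T_{\mathsf C})\le2$. The risk of the assumed estimator is therefore at most

$$n^{1/4-\delta}\le2K^{1-4\delta}\le|\theta_s|^2/8 .$$

Let $E$ be the event that the decoder applied to $\hat\theta$ lists a satisfying assignment. By Lemma 6(iii), $\mathbb P_{\theta_s}(E)\ge1/2$.

The likelihood ratio of $N(\theta_s,I_n)$ to $N(0,I_n)$ has second moment $e^{|\theta_s|^2}\le e^L$ under the latter law. By the Cauchy–Schwarz inequality, $\mathbb P_0(E)\ge e^{-L}/4$.

The estimator reads only polynomially many digits of its input. Under $\mathbb P_0$, these digits can be sampled from fair bits in polynomial time, with total variation error at most $2^{-n}$. We can thus construct a circuit $\mathsf C'$ of polynomial size that takes the random bits as input, runs the estimator and the decoder, and accepts if it finds a satisfying assignment of $\mathsf C$. It has two properties:

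- if $\mathsf C$ is unsatisfiable, so is $\mathsf C'$;
- if $\mathsf C$ is uniquely satisfiable, $\mathsf C'$ accepts at least a fraction $2^{-2L-3}$ of its inputs.

*Step 2: reducing the number of inputs.* Let $H$ be a uniformly random affine map from $\mathbb F_2^{2L+4}$ to the input space of $\mathsf C'$. Its values are uniform and pairwise independent. In the uniquely satisfiable case, the number $V$ of satisfying assignments of $\mathsf C'\circ H$ has $\mathbb EV\ge2$ and $\operatorname{Var}V\le\mathbb EV$. Hence

$$\mathbb P(V>0)\ge\frac{(\mathbb EV)^2}{\mathbb EV^2}\ge\frac23 .$$

The circuit $\mathsf C'\circ H$ has $2L+4\le K^{1-\delta/2}$ inputs.

*Step 3: iteration.* The Valiant–Vazirani reduction [27] adds random constraints to a circuit with $K$ inputs, in polynomial time. It keeps an unsatisfiable circuit unsatisfiable, and it makes a satisfiable circuit uniquely satisfiable with probability at least $1/(CK)$.

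One round consists of this reduction followed by Steps 1 and 2. It turns a circuit with $K$ inputs and size $z\ge K$ into one with at most $K^{1-\delta/2}$ inputs and size at most $z^C$. It always preserves unsatisfiability, and it preserves satisfiability with probability at least $1/(CK)$.

After $r=O(\log\log z)$ rounds, at most $K_0$ inputs remain, and we try all assignments. The final size is at most $z^{C^r}=\exp((\log z)^{O(1)})$. A satisfiable circuit is accepted with probability at least $(Cz)^{-r}$, and an unsatisfiable one is never accepted. Repeating the procedure $O((Cz)^r)$ times decides circuit satisfiability within the stated time. $\square$

## Appendix

**Proof of (2).** For any $m$ functions $f_1,\dots,f_m$ with values in $[0,1]$, the progressive mixture rule [2] satisfies

$$\mathbb E\|\hat f-\eta\|^2\le\min_j\|f_j-\eta\|^2+C\,\frac{\log m}{n}.\tag{9}$$

Applying (9) to a net of $\mathcal F$ in $L_2(\mu)$ of radius $n^{-1/(2+p)}$ gives the first bound.

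By symmetrization and contraction, the regret of least squares is at most four times the expected Rademacher average of $\mathcal F$. The entropy integral bound [25, Lemma 10] and Jensen's inequality bound this average by

$$4\alpha+\frac{12}{\sqrt n}\int_\alpha^1\rho^{-p/2}\,d\rho$$

for every $\alpha\in(0,1)$. The choice $\alpha=n^{-1/p}$ gives the second bound. $\square$

**Proof of (3).** Theorem 1 of [19] states that $\mathbb E|\hat\theta^{\rm ls}-\mathbb E\hat\theta^{\rm ls}|^2\le CW(T)$ for every closed convex $T$ and every $\theta\in T$. The projection inequality then gives

$$\mathbb E|\hat\theta^{\rm ls}-\theta|^2\le\mathbb E\langle Z,\hat\theta^{\rm ls}-\theta\rangle=\mathbb E\langle Z,\hat\theta^{\rm ls}-\mathbb E\hat\theta^{\rm ls}\rangle\le C\sqrt{nW(T)}.\qquad\square$$

**Proof of Lemma 5.** We use the theorem of Guruswami and Sudan [15]. Given $j$ distinct points of $\mathbb F_q^2$, one can list, in time polynomial in $q$, all polynomials of degree less than $k$ whose graphs contain more than $\sqrt{kj}$ of the points.

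Let $u_1^*\ge\dots\ge u_{q^2}^*$ be the ordered absolute values of the coordinates of $u$, and put $u^*_{q^2+1}=0$. Let $S_j$ be the set of the first $j$ positions in this order. Run the algorithm on every $S_j$ and merge the lists. If $s$ is not listed, then $\#(G_s\cap S_j)\le\sqrt{kj}$ for all $j$. Therefore

$$|\langle u,\mathbf 1_{G_s}\rangle|\le\sum_j(u_j^*-u_{j+1}^*)\sqrt{kj}\le\sqrt k\sum_j\frac{u_j^*}{\sqrt j}\le\sqrt{k(1+2\log q)}\;|u| .\qquad\square$$

**Proof of Lemma 6.** Part (i) follows from $w_j\le h$ and $w_j^2\le4R^2/j$.

For (ii), order the coordinates of $u$ by decreasing absolute value, as above. Assigning $w_j$, with the sign of $u$, to the $j$th position gives a maximizer over $M$. Let $v_j\in\{-1,0,1\}^N$ carry these signs on the first $j$ positions and vanish elsewhere. Put $\Sigma_j=w_1+\dots+w_j$. Then

$$u=\sum_j(u_j^*-u_{j+1}^*)\,v_j,\qquad\max_{v\in M}\langle u,v\rangle=\sum_j(u_j^*-u_{j+1}^*)\,\Sigma_j .$$

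If $|\langle u,\theta_s\rangle|$ exceeds this maximum, then for some $j$

$$|\langle v_j,\theta_s\rangle|>\Sigma_j\ge jw_j\ge\min(jh,R\sqrt j).$$

Since $|\langle v_j,\theta_s\rangle|\le jh$, it follows that $|\langle v_j,\theta_s\rangle|>R\sqrt j=R|v_j|$. It is thus enough to run the decoder on $v_1,\dots,v_N$.

For (iii), we have $\langle u,\theta_s\rangle\ge|\theta_s|^2/2$ and $0<|u|\le3|\theta_s|/2$. Hence $\langle u,\theta_s\rangle\ge|\theta_s||u|/3>R|u|$. $\square$

**Proof of Lemma 7.** The convex hull is contained in the sum of the ball of radius $\varepsilon$ and $\operatorname{conv}(\Theta\cup\{0\})$. We cover each summand at radius $\rho/2$.

The first needs one ball if $\rho\ge2\varepsilon$. Otherwise its entropy is at most $d\log(1+4\varepsilon/\rho)\le2d(2\varepsilon/\rho)^p$.

The second needs one ball if $\rho\ge2r$. Otherwise we use Maurey's argument. Write a point of the hull as an expectation over $\Theta\cup\{0\}$. The average of $l=\lceil4r^2/\rho^2\rceil\le8r^2/\rho^2$ independent draws has mean squared distance at most $r^2/l\le\rho^2/4$ from that point. There are at most $(\#\Theta+1)^l$ such averages. $\square$
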